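\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\one{\mathbf{1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[The time of Glauber dynamics with dense initial sets]{The time of zero-temperature Glauber dynamics with dense initial sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study zero-temperature Glauber dynamics, the two-way version of $d$-neighbour bootstrap percolation, started from a dense random set of plus sites. For every $d\geq 3$ we prove that a site of $\Z^d$ fails to fixate by time $t$ with probability $\exp(-t/(\log t)^{O(1)})$, and hence that consensus on the torus $(\Z/n\Z)^d$ takes time $\log n\,(\log\log n)^{O(1)}$. Earlier bounds, going back to Fontes, Schonmann and Sidoravicius, were stretched exponential. The main step is to show that the spectral gap in a box of side $L$ with plus boundary is at least $(\log L)^{-O(1)}$. Up to logarithms, this is the zero-temperature case of a prediction of Huse and Fisher.
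\end{abstract}

\maketitle

\section{Introduction}

In \emph{zero-temperature Glauber dynamics} on $\Z^d$, or on the torus $\T_n^d=(\Z/n\Z)^d$, every site is either plus or minus, and carries an independent Poisson clock of rate $1$. When its clock rings, a site takes the state held by the majority of its $2d$ neighbours, tossing a fair coin if they are evenly split. We write $\eta_t$ for the set of minus sites at time $t$, and $\P_p$ for the law of the process in which each site is initially plus with probability $p$ and minus with probability $q=1-p$, independently.

Bootstrap percolation \cite{CLR} is the one-way version of this process: in the $r$-neighbour model a site becomes plus (or infected) once $r$ of its neighbours are, and never changes back. The time it takes to infect $\T_n^d$ from a dense initial set was determined by Bollob\'as, Holmgren, Smith and Uzzell \cite{BHSU} for $r=d$, and by Bollob\'as, Smith and Uzzell \cite{BSU} for all thresholds, provided $q\to0$ quickly enough. Balister, Bollob\'as and Smith \cite{BBS} treated a much wider range of $p$ in two dimensions. When $r=d$, the cheapest way to protect a site for time $t$ is to leave uninfected a rod of length about $2t$ and thickness $2$. The tail of the infection time is therefore exponential, and the time on the torus is logarithmic.

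Much less is known when sites can change in both directions. Fontes, Schonmann and Sidoravicius \cite{FSS} used bootstrap percolation to prove that if $d\geq2$ and $p$ is close to $1$, then every site is eventually plus, and Morris \cite{Morris} showed that any $p>1/2$ suffices if $d$ is large in terms of $p$. As for the time, it is proved in \cite{FSS} that
\[
\P_p(0\in\eta_t)\leq\exp\big(-t^{1/d-o(1)}\big),
\]
and that the exponent $1/2$ is correct when $d=2$. The argument depends on the time needed to erase a cube of minus sites of side $L$. This time was later shown to be at most $L^2(\log L)^{O(1)}$, by Caputo, Martinelli, Simenhaus and Toninelli \cite{CMST} for $d=3$ and by Lacoin \cite{Lacoin} for $d\geq4$, but an input of that kind cannot take the exponent beyond $1/2$. Damron, Petrov and Sivakoff \cite{DPS} obtained a nearly exponential bound for a different model, in two dimensions, in which ties are broken with a strong bias towards plus.

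In this paper we determine the exponent in all the remaining dimensions. It is $1$, as in the one-way model.

\begin{theorem}\label{th:main}
For each $d\geq3$ there is $q_0>0$ such that, if $0<q\leq q_0$, then on $\Z^d$
\[
qe^{-t}\leq\P_p\big(0\in\eta_s\text{ for some }s\geq t\big)\leq\exp\big(-t/(\log t)^{66}\big)
\]
for all sufficiently large $t$.
\end{theorem}

Let $T$ be the first time at which every site of the torus is plus.

\begin{theorem}\label{th:torus}
Let $d\geq3$ and fix $0<q\leq q_0$. Then on $\T_n^d$, with high probability as $n\to\infty$,
\[
\log n\leq T\leq\log n\,(\log\log n)^{67}.
\]
\end{theorem}

The lower bounds are trivial. We have not tried to optimize the powers of the logarithms, and our method does not remove them.

Why should the answer change at $d=3$? A round droplet of radius $R$ should cost about $\exp(-R^{d-1})$ to create, and it lasts for time about $R^2$. In two dimensions this is a much cheaper way to survive than a rod, in three it is equally expensive, and in higher dimensions it is worse. On such grounds Huse and Fisher \cite{HF} predicted that correlations in the plus phase of the low-temperature Ising model decay like $\exp(-\sqrt t)$ for $d=2$, and exponentially for $d\geq3$. The corresponding prediction in a box with plus boundary (see \cite{BM}) is that the spectral gap has order $1/L$ for $d=2$ and order $1$ for $d\geq3$. At zero temperature the first statement is known \cite{CMST}, while for $d\geq3$ the results quoted above give only $L^{-2}(\log L)^{-O(1)}$.

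Our main work is to prove the second statement up to logarithms. Minus sites never escape from a box, so the dynamics may be viewed as a Markov chain on the subsets of $[L]^d$. Let $\lambda_d(L)$ be its spectral gap, let $\tau$ be the time at which it reaches the empty set, and let $|\partial\eta|$ be the \emph{perimeter} of $\eta$: the number of edges of $\Z^d$ with exactly one end in $\eta$.

\begin{theorem}\label{th:gap}
Let $d\geq3$ and $L\geq2$. Then $c(\log L)^{-63}\leq\lambda_d(L)\leq1$. Moreover, for every initial set $\eta\subset[L]^d$ and every $t\geq0$,
\begin{equation}\label{eq:survive}
\P_\eta(\tau>t)\leq\exp\big(C|\partial\eta|\log L-ct(\log L)^{-63}\big).
\end{equation}
\end{theorem}

Here and below, $c$ and $C$ are positive constants that depend only on $d$ and may change from line to line. The bound \eqref{eq:survive} says that a set of any shape disappears in a time that is essentially at most its perimeter. For $d=3$ it is a discrete counterpart of the Evans--Spruck bound on the extinction time of mean curvature flow \cite{ES}, and it contains the upper bound of \cite{CMST}. The proof does not use that bound.

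We now describe the ideas behind these results. It is enough to prove Theorem \ref{th:gap} for $d=3$. Touch a configuration with a plane, and consider the part of it within polylogarithmic distance of that plane. If this cap has width $a$, then it should be erased in time about $a^2$, and so contribute about $a^{-2}$ to the gap. A packing argument shows that these contributions add up to at least $(\log L)^{-O(1)}$, whatever the configuration. This is a discrete form of the fact that a closed surface has total Gauss curvature at least $4\pi$ on its convex part.

The difficulty is that the cap may be a long thin ridge, pointing in any direction, and we must erase it in a time governed by its \emph{width}. Comparison with random planar surfaces, as in \cite{CMST,CMT}, only gives a time governed by its length. We need barriers shaped like saddles. Curved barriers were obtained by Laslier and Toninelli \cite{LT} from asymptotics for tilings of a hexagon. Ours come from a simpler source: a random monotone surface on a thin cylinder is flat across the cylinder but wanders like a random walk along it, and so it forms a valley with probability bounded away from zero.

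To pass from boxes to $\Z^d$, we show that the number of initial minus sites that ever come to interact with a given one has an exponential tail. This takes the place of the multi-scale argument of \cite{FSS}.

The same spectral setting gives a short proof of a lower bound for cubes.

\begin{theorem}\label{th:cube}
Let $d\geq2$, let $L$ be large, and let $\eta=[L]^d$. Then
\[
\P_\eta\big(\tau\leq cL^2/\log L\big)\leq\exp(-L^{d-1}).
\]
\end{theorem}

A lower bound of this order is known for $d\leq3$ \cite{CMST}, but we are not aware of one for $d\geq4$. Together with \cite{Lacoin}, it shows that a cube lasts for time $L^{2+o(1)}$ in every dimension, as predicted by the Lifshitz law.

The paper is organized as follows. Section \ref{se:prelim} contains the spectral preliminaries and the reduction to three dimensions. We construct the barriers in Section \ref{se:surf} and use them in Section \ref{se:gap} to prove Theorem \ref{th:gap}. Theorems \ref{th:main} and \ref{th:torus} are deduced in Section \ref{se:main}, and Theorem \ref{th:cube} is proved in Section \ref{se:cube}.

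\section{Spectral preliminaries}\label{se:prelim}

We couple processes with different initial sets by using the same clocks and coins. This coupling preserves inclusion.

Let $\Lambda=[L]^d$. A site is \emph{neutral} for $\eta\subset\Lambda$ if exactly $d$ of its neighbours lie in $\eta$, and \emph{unstable} if more than $d$ of its neighbours are in the state opposite to its own. A neutral site flips at rate $1/2$ and preserves the perimeter. An unstable site flips at rate $1$ and reduces it. No other site can flip. For a set of sites $U$ and a function $f$ on the subsets of $\Lambda$, put
\[
(G_Uf)(\eta)=\frac12\sum_{v\in U\text{ neutral}}\big(f(\eta\triangle\{v\})-f(\eta)\big)-\big|\{v\in U\text{ unstable}\}\big|\,f(\eta).
\]
Norms and inner products are taken with respect to counting measure. The matrix $G_U$ is symmetric, and
\[
\cE_U(f):=-\langle f,G_Uf\rangle=\sum_{v\in U}\cE_{\{v\}}(f)
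\]
is a sum of non-negative terms. The entry $e^{tG_U}(\eta,\eta')$ is the probability that the process in which only the sites of $U$ are updated passes from $\eta$ to $\eta'$ in time $t$ with no drop in perimeter.

The generator of the dynamics is $G_\Lambda+J$, where $J(\eta,\eta')=1$ if $\eta'$ is obtained by flipping an unstable site of $\eta$, and $J(\eta,\eta')=0$ otherwise. When the sets are ordered by perimeter this matrix is block triangular, so it has the same eigenvalues as $G_\Lambda$. Thus
\[
\lambda_d(L)=\min\big\{\cE_\Lambda(f):\|f\|=1,\ f(\emptyset)=0\big\}.
\]
Clearly $\lambda_d(L)$ is non-increasing in $L$, and testing with the indicator of a singleton gives $\lambda_d(L)\leq1$.

\begin{lemma}\label{le:weights}
Let $L\geq2$ and suppose that $\lambda=\lambda_d(L)>0$. Then for all $\eta\subset\Lambda$ and $t\geq0$,
\[
\P_\eta(\tau>t)\leq2\,(2L^d/\lambda)^{|\partial\eta|}e^{-\lambda t/2}.
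\]
\end{lemma}

\begin{proof}
Restrict all matrices to non-empty sets. Let $b=2L^d/\lambda$, and let $D$ be the diagonal matrix with entries $b^{|\partial\eta|}$. It commutes with $G_\Lambda$. The row and column sums of $D^{-1}JD$ are at most $L^d/b=\lambda/2$, so $\|D^{-1}e^{t(G_\Lambda+J)}D\|\leq e^{-\lambda t/2}$. Hence
\[
\P_\eta(\tau>t)=\big(e^{t(G_\Lambda+J)}\one\big)(\eta)\leq b^{|\partial\eta|}e^{-\lambda t/2}\|D^{-1}\one\|.
\]
A finite set is determined by its boundary edges, so $\|D^{-1}\one\|^2\leq(1+b^{-2})^{2dL^d}\leq4$.
\end{proof}

\begin{lemma}\label{le:three}
If $d>3$ and $L\geq2$, then $\lambda_d(L)\geq\lambda_3(L)/2$.
\end{lemma}

\begin{proof}
Divide $\Lambda$ into the slices $[L]^3\times\{w\}$, where $w\in[L]^{d-3}$, ordered lexicographically. Suppose that all slices after $w$ are free of minus sites. Then they remain so, since each of their sites has at most $d-3$ minus neighbours. Each site of the slice $w$ has at most $d-3$ minus neighbours in other slices, so the process in that slice is dominated by the three-dimensional dynamics.

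It follows that $\tau$ is dominated by a sum of $L^{d-3}$ independent copies of the extinction time of $[L]^3$. By Lemma \ref{le:weights}, $\max_\eta\P_\eta(\tau>t)=O(e^{-\mu t})$ as $t\to\infty$ for every $\mu<\lambda_3(L)/2$. On the other hand, $e^{-\lambda_d(L)t}$ is the norm of the symmetric matrix $e^{tG_\Lambda}$ restricted to non-empty sets. This is at most its largest row sum, and so at most $\max_\eta\P_\eta(\tau>t)$.
\end{proof}

\section{Monotone surfaces}\label{se:surf}

In this section and the next, $d=3$ and $L$ is sufficiently large. Fix
\[
h=\lceil(\log L)^3\rceil\qquad\text{and}\qquad K=h^2.
\]
These will be the height of a cap and the aspect ratio of the region in which it is erased.

A \emph{scale} is a number $a=2^jh^2\leq4L$, where $j\geq0$ is an integer. Among the unit vectors $\nu$ with $\max_{j,k}(\nu_j-\nu_k)\geq1/2$, fix $O(K^2)$ \emph{directions} such that every such vector is within $1/K$ of one of them. A \emph{tube} is specified by a scale $a$, a direction $\nu$, and a centre $o\in a\Z^3$ within distance $a$ of $\Lambda$. Its \emph{axis} is the line $o+\R\nu$, and we associate with it the sets
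\begin{align*}
Q&=\{v\in\Z^3:|(v-o)\cdot\nu|\leq Ka,\ \operatorname{dist}(v,o+\R\nu)\leq9a\},\\
Q^+&=\{v\in\Z^3:|(v-o)\cdot\nu|\leq(K+1)a,\ \operatorname{dist}(v,o+\R\nu)\leq10a\}.
\end{align*}
We denote the tube by $Q$. Note that $Q^+$ contains every site within distance $a$ of $Q$, and that $|Q|\leq L^4$. For the rest of this section we fix a tube with $\nu_1-\nu_2\geq1/2$.

A \emph{surface} is a set $S\subset\Z^3$ that is closed downwards in the coordinatewise order, and that meets, but does not contain, each vertical column. We identify it with its height function $S(x,y)=\max\{z:(x,y,z)\in S\}$, which is non-increasing in both variables. Let $\Gamma(S)$ be the finite set of surfaces that agree with $S$ outside $Q$.

Since $Q$ meets each column in an interval, $\Gamma(S)$ consists of the non-increasing functions whose value at each $(x,y)$ lies in a certain fixed interval $[j^-(x,y),j^+(x,y)]$. Given $S'\in\Gamma(S)$, the heights that the column $(x,y)$ may take when the other columns are held fixed therefore form the interval with ends
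\begin{equation}\label{eq:range}
\begin{gathered}
\max\{S'(x+1,y),S'(x,y+1),j^-(x,y)\},\\
\min\{S'(x-1,y),S'(x,y-1),j^+(x,y)\}.
\end{gathered}
\end{equation}
We call this interval the \emph{range} of the column.

An \emph{ideal round} chooses a parity by a fair coin, and resamples each column whose value of $x-y$ has that parity, uniformly from its range. It preserves the uniform measure on $\Gamma(S)$. We couple ideal rounds from different surfaces by using the same parity, and the same quantile in each column. By \eqref{eq:range}, this coupling preserves the relation $S'\leq S''\leq S'+h$.

The next lemma is Wilson's argument \cite{Wilson}, applied to column updates as in \cite{CMST}.

\begin{lemma}\label{le:wilson}
If $S_0\leq\bar S_0$ are in $\Gamma(S)$, then after $a^2K^2h$ coupled ideal rounds the two surfaces coincide with probability at least $1-L^{-100}$.
\end{lemma}

\begin{proof}
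Let $\delta(i)$ be the sum of the differences in height over the diagonal $x-y=i$. It vanishes unless $|i-i_0|\leq2Ka$, where $i_0=o_1-o_2$. When a column is resampled, its expected height is the midpoint of its range. Removing $j^\pm$ from \eqref{eq:range} can only increase the difference between the midpoints for the two surfaces. Once they are removed, the lower end at $(x,y)$ and the upper end at $(x+1,y+1)$ are the maximum and minimum of the same two heights, one from each adjacent diagonal. So after one round the expected value of $\delta(i)$ is at most
\[
\tfrac12\delta(i)+\tfrac14\delta(i-1)+\tfrac14\delta(i+1).
\]
The expectation of $\sum_i\delta(i)\cos\big(\pi(i-i_0)/(6Ka)\big)$ therefore contracts by a factor $1-c/(Ka)^2$ in each round. This sum is at most $|Q|$, and is at least $1/2$ if the surfaces differ. The probability that they differ at the end is thus at most $2|Q|e^{-ch}$.
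\end{proof}

We now construct the barrier. It lies above a given plane near both ends of the tube, dips below the plane in the middle, and is nowhere much lower than the plane.

\begin{lemma}\label{le:barrier}
Let $u\in[1,2]^3$, and let $v_0$ be a site within distance $a$ of $o$. There is a surface $S$ such that, with probability at least $1-L^{-100}$, a uniformly random $S'\in\Gamma(S)$ has the following properties.
\begin{enumerate}
\item[(a)] $S'$ contains every $v\in Q^+$ with $u\cdot(v-v_0)\leq-h$, and every $v\in Q^+$ with $u\cdot(v-v_0)\leq0$ and $|(v-o)\cdot\nu|\geq Ka/2$.
\item[(b)] $v_0\notin S'$.
\item[(c)] The range of every column has length at most $h$.
\end{enumerate}
\end{lemma}

Here is an outline of the proof. We encode a surface by its level lines, and wrap these around a cylinder of circumference $N$, a large multiple of $a$. The level lines can then be sampled by a classical, exactly solvable Markov chain of non-colliding walks. At each step the walks are equally spaced, up to an error of $(\log L)^2$, while their centre of mass is a random walk with step variance of order $1/a$. Over the length $Ka=h^2a$ of the tube the centre of mass moves by order $h$, so the required shape is a typical fluctuation.

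\begin{proof}
Translate so that $v_0=0$, and put $\ell=(\log L)^2$ and $I=2Ka$. For a site $v=(x,y,z)$ write $i=x-y$. Since $\nu_1-\nu_2\geq1/2$, the sites of $Q^+$ satisfy
\begin{equation}\label{eq:transverse}
|i|<I\qquad\text{and}\qquad z=\kappa i+O(a),
\end{equation}
where $\kappa=\nu_3/(\nu_1-\nu_2)\in[-2,2]$. Those with $|(v-o)\cdot\nu|\geq Ka/2$ also satisfy $|i|\geq I/10$.

\emph{Step 1: level lines.} Let $X_z(i)$, for $z,i\in\Z$, be integers with
\[
X_z(i)<X_{z+1}(i)\qquad\text{and}\qquad X_z(i+1)-X_z(i)\in\{0,1\}.
\]
These two conditions say exactly that the set
\begin{equation}\label{eq:paths}
S=\{(x,y,z):X_z(x-y)\leq z-y\}
\end{equation}
is closed downwards. Let $N=C_0a$, where $C_0$ is a large integer constant, and let
\[
\rho=\frac{u_1+u_2}{u_1+u_2+u_3}\in[1/2,4/5]\qquad\text{and}\qquad m=\lfloor\rho N\rfloor.
\]
We consider only families with $X_{z+m}=X_z+N$. For these, $S$ is a surface with period $(m-N,m-N,m)$. By \eqref{eq:transverse}, we may choose $C_0$ so that for each $i$ the sites of $Q^+$ with $x-y=i$ have their values of $z$ in an interval of length less than $m/2$. In particular, the translates of $Q^+$ by multiples of the period are disjoint.

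\emph{Step 2: the Markov chain.} For $X=(X_1,\dots,X_m)$ with $X_1<\dots<X_m<X_1+N$, let
\[
\Delta(X)=\prod_{j<k}2\sin\frac{\pi(X_k-X_j)}{N},\qquad\text{and let}\qquad\omega_j=\exp\Big(\frac{2\pi\mathrm{i}}{N}\Big(j-\frac{m+1}{2}\Big)\Big)
\]
for $j\in[m]$. By Vandermonde's identity, $\Delta(X)$ is a fixed unimodular multiple of $\det(\omega_j^{X_k})_{j,k}$. The set of the $\omega_j$ is closed under inversion, so multilinearity gives, for $\gamma>0$ and either choice of sign,
\begin{equation}\label{eq:eigen}
\sum_{\xi\in\{0,1\}^m}\gamma^{|\xi|}\Delta(X\pm\xi)=Z(\gamma)\Delta(X),\qquad\text{where}\quad Z(\gamma)=\prod_{j=1}^m(1+\gamma\omega_j).
\end{equation}
Here $|\xi|=\sum_k\xi_k$, and $\Delta(X\pm\xi)$ is zero if two of the points coincide modulo $N$ and positive otherwise. Hence we may define a Markov chain that moves from $X$ to $X+\xi$ with probability
\[
\frac{\gamma^{|\xi|}\Delta(X+\xi)}{Z(\gamma)\Delta(X)}.
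\]
By \eqref{eq:eigen} with the minus sign, the law proportional to $\Delta^2$ on $m$-subsets of $\Z/N\Z$ is stationary. Start the chain at $i=-I$ from this law, with a labelling to be chosen below, and run it until $i=I$. Extend the paths to be constant outside this interval, and let $S$ be the resulting random surface.

The probability of a trajectory depends only on $X(-I)$ and $X(I)$. Consequently, given $S$ outside the translates of $Q$, all the periodic surfaces that complete it are equally likely. Let $\tilde S$ be a second, conditionally independent, completion. Then $\tilde S$ has the same law as $S$, and given $S$ it agrees on $Q^+$ with a uniformly random $S'\in\Gamma(S)$.

\emph{Step 3: flatness.} Let $\bar X(i)=m^{-1}\sum_{z=1}^m(X_z(i)-zN/m)$. Say that the surface is \emph{flat} if
\begin{equation}\label{eq:flat}
|X_z(i)-zN/m-\bar X(i)|\leq\ell\qquad\text{for all }z\in\Z\text{ and }|i|\leq I.
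\end{equation}
The stationary law is determinantal on $\{0,\dots,N-1\}$, with the projection kernel $N^{-1}\sum_j\omega_j^{x-x'}$. The number of points in an arc is therefore a sum of independent Bernoulli variables \cite[Theorem 7]{HKPV}, with mean $m/N$ times the length of the arc. The variance is the sum of the squared modulus of the kernel over $x$ in the arc and $x'$ outside it. Since the modulus is at most $|N\sin(\pi(x-x')/N)|^{-1}$, the variance is $O(\log N)$.

By Bernstein's inequality, the count differs from its mean by more than $\ell/10$ with probability at most $e^{-c\ell}$. If this happens for no arc at step $i$, then $X_{z'}(i)-X_z(i)$ is within $\ell$ of $(z'-z)N/m$ for all $z$ and $z'$. A union bound shows that $S$ is flat with probability at least $1-e^{-c\ell}$.

\emph{Step 4: the centre of mass.} By \eqref{eq:eigen}, the generating function of $|\xi|$ given $X$ is $s\mapsto Z(\gamma s)/Z(\gamma)$, which does not depend on $X$. So the increments $|\xi|/m$ of $\bar X$ are independent and identically distributed. Let
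\[
\epsilon=(u_1+u_2)\Big(\frac1\rho-\frac Nm\Big)=O(1/N)\qquad\text{and}\qquad W(i)=(u_1+\kappa\epsilon)i-(u_1+u_2)\bar X(i).
\]
The mean of $|\xi|/m$ is $m^{-1}\sum_j\gamma\omega_j/(1+\gamma\omega_j)$. This is at most $1/5$ when $\gamma=1/6$ and at least $4/5$ when $\gamma=6$. Since $u_1/(u_1+u_2)\in[1/3,2/3]$, we may choose $\gamma\in[1/6,6]$ so that the steps of $W$ have mean zero.

As $|\arg\omega_j|\leq4\pi/5$, the first four cumulants of $|\xi|$ are $O(N)$. Comparing the sum with an integral, we find that its variance is
\[
\sum_{j=1}^m\frac{\gamma\omega_j}{(1+\gamma\omega_j)^2}=\frac N\pi\cdot\frac{\gamma\sin(\pi m/N)}{|1+\gamma e^{\pi\mathrm{i}m/N}|^2}+O(1)=\Theta(N).
\]
Thus the steps of $W$ have variance $\Theta(1/a)$ and fourth moment $O(1/a^2)$, and there are $4h^2a$ of them. Shifting the labels by one changes $\bar X$ by $N/m$, so we may choose the initial labelling so that $W(-I)=h/2+O(1)$.

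Fix a continuous function $\psi:[-1,1]\to[-1/2,1/2]$ with $\psi(0)=-1/2$, and with $\psi(s)=1/2$ for $|s|\geq1/10$. By the invariance principle for triangular arrays, along any sequence of parameters with $L\to\infty$, a subsequence of the processes $W(\lfloor sI\rfloor)/h$ converges to a non-degenerate Brownian motion started from $1/2$. Hence the event
\begin{equation}\label{eq:valley}
|W(i)-h\psi(i/I)|\leq h/10\qquad\text{for all }|i|\leq I
\end{equation}
has probability bounded below by an absolute constant.

\emph{Step 5: conclusion.} By Step 3, Step 4 and Markov's inequality, we can fix a flat realization $S$ that satisfies \eqref{eq:valley}, and for which $\tilde S$ is flat with conditional probability at least $1-L^{-100}$. Suppose that $\tilde S$ is flat, and write $\tilde X_z(i)$ for its paths. For each $i$ there is some $z$ with $\tilde X_z(i)=X_z(i)$, by the choice of $C_0$. So the two centres of mass differ by at most $2\ell$.

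Substituting $x=y+i$ in \eqref{eq:paths}, we see that $v=(x,y,z)$ lies in $\tilde S$ if and only if
\[
u\cdot v\leq u_1i+(u_1+u_2+u_3)z-(u_1+u_2)\tilde X_z(i).
\]
By \eqref{eq:flat}, the right-hand side is $u_1i+\epsilon z-(u_1+u_2)\bar X(i)+O(\ell)$. For $v\in Q^+$ this equals $W(i)+O(\ell)$, by \eqref{eq:transverse}, and so it is within $h/5$ of $h\psi(i/I)$. Properties (a) and (b) follow.

Finally, suppose that the range of the column $(x,y)$ has length $r\geq1$. Then there are $r$ consecutive values of $z$ for which $(x,y,z)\in Q$, $(x-1,y-1,z)\in\tilde S$ and $(x+1,y+1,z)\notin\tilde S$. For each of these, $z-\tilde X_z(x-y)\in\{y-1,y\}$. Since $N/m\geq5/4$, flatness forces $r=O(\ell)$, which proves (c).
\end{proof}

\section{Ridges and the spectral gap}\label{se:gap}

Let $\cD$ be the set of vectors $u=(s_1,s_2,1)$ with $s_1,s_2\in[1,2]\cap L^{-2}\Z$. Given a tube $Q$, a vector $u\in\cD$, and a site $v_0\in\Lambda$ within distance $a$ of the centre of $Q$, let $B(Q,u,v_0)$ be the family of sets $\eta\subset\Lambda$ such that
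\begin{enumerate}
\item[(i)] $v_0\in\eta$, and $u\cdot(v-v_0)\leq0$ for all $v\in\eta$;
\item[(ii)] every $v\in\eta\cap Q^+$ with $u\cdot(v-v_0)\geq-h$ is within distance $8a$ of the axis.
\end{enumerate}
Let $B_Q$ be the union of these families over $u$ and $v_0$. If $\eta\in B_Q$ then we say that $\eta$ \emph{has a ridge in $Q$}.

We prove two lemmas. The first says that a ridge in a tube of scale $a$ contributes about $a^{-2}$ to the gap, and the second says that every non-empty set has enough ridges.

\begin{lemma}\label{le:local}
For every tube $Q$ of scale $a$, and every function $f$,
\[
\|\one_{B_Q}f\|^2\leq a^2h^8\,\cE_Q(f)+L^{-10}\|f\|^2.
\]
\end{lemma}

\begin{proof}
After permuting coordinates we may assume that $\nu_1-\nu_2\geq1/2$. The vectors of $\cD$ still lie in $[1,2]^3$. Let $Q_0$ and $Q_1$ be the sets of sites of $Q$ with $x-y$ even and odd respectively, let $M=a^2K^2h=a^2h^5$, and put
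\[
R=\tfrac12\big(e^{h^3G_{Q_0}}+e^{h^3G_{Q_1}}\big).
\]
This is a symmetric matrix with spectrum in $[0,1]$. Since $(1-r^M)^2\leq M(1-r)$ for $r\in[0,1]$, and $1-e^{-s}\leq s$,
\begin{equation}\label{eq:dirichlet}
\|f-R^Mf\|^2\leq M\langle f,(1-R)f\rangle\leq\tfrac12a^2h^8\,\cE_Q(f).
\end{equation}
We claim that each $B=B(Q,u,v_0)$ satisfies
\begin{equation}\label{eq:erase}
\sum_{\eta'\in B}R^{2M}(\eta,\eta')\leq L^{-50}\qquad\text{for all }\eta\in B.
\end{equation}
Given this, $\|\one_BR^M\|^2=\|\one_BR^{2M}\one_B\|\leq L^{-50}$. There are at most $L^8$ pairs $(u,v_0)$, so $\|\one_{B_Q}R^Mf\|^2\leq L^{-42}\|f\|^2$. Together with \eqref{eq:dirichlet}, this proves the lemma.

It remains to prove \eqref{eq:erase}. A \emph{real round} chooses $Q_0$ or $Q_1$ by a fair coin, and runs the Glauber dynamics in that set for time $h^3$ with all other sites frozen. The entries of $R$ are at most the transition probabilities of a real round. So it suffices to show that, starting from $\eta\in B$, the site $v_0$ is minus after $2M$ real rounds with probability at most $L^{-50}$.

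Take $S$ from Lemma \ref{le:barrier}, let $S_0$ be uniform in $\Gamma(S)$, and let $S_1,S_2,\dots$ be obtained from it by ideal rounds. Each $S_j$ is uniform and $2M\leq L^3$, so with probability at least $1-L^{-96}$ all of $S_0,\dots,S_{2M}$ satisfy (a), (b) and (c).

Suppose that $S_0$ satisfies (a), and let $\bar S_0$ be the union of $S_0$ with the downward closure of $\eta\cap Q$. By (i), (ii) and (a), every site $v\in(\eta\cap Q^+)\setminus S_0$ is within $8a$ of the axis and has $|(v-o)\cdot\nu|<Ka/2$. Hence all the sites within distance $h$ of such a $v$ belong to $Q$. Those below $v$ at $\ell_1$ distance exactly $h$ belong to $S_0$, by (i) and (a), and therefore so do all the sites further below. We conclude that
\[
\bar S_0\in\Gamma(S),\qquad S_0\leq\bar S_0\leq S_0+h,\qquad\text{and}\qquad\eta\cap Q^+\subset\bar S_0.
\]
Only sites of $Q$ are updated, so by monotonicity it is enough to consider real rounds started from $\bar S_0$ in place of $\eta$.

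First let $\bar S_1,\bar S_2,\dots$ be obtained by ideal rounds, coupled with those of $S_0$. Then $S_j\leq\bar S_j\leq S_j+h$. If $S_j$ satisfies (c), it follows from \eqref{eq:range} that all the ranges of $\bar S_j$ have length at most $2h$. By Lemma \ref{le:wilson} and (b), with probability at least $1-L^{-95}$ this holds for every $j\leq2M$, and also $v_0\notin\bar S_{2M}$.

Now consider a real round applied to an element of $\Gamma(S)$. A surface has no unstable sites, and its neutral sites are exactly those whose flip leaves a surface. So the heights of the chosen columns perform independent symmetric random walks on their ranges, with rate $1/2$ in each direction. On a range of length at most $2h$, such a walk has spectral gap at least $c/h^2$, and after time $h^3$ it is within $e^{-ch}$ of uniform in total variation. We may therefore couple the real and ideal rounds so that they agree for as long as the ranges have length at most $2h$, except with probability $2M|Q|e^{-ch}$. This proves \eqref{eq:erase}.
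\end{proof}

\begin{lemma}\label{le:geometry}
For every non-empty $\eta\subset\Lambda$,
\[
\sum_{Q\,:\,\eta\in B_Q}a_Q^{-2}\geq ch^{-6},
\]
where $a_Q$ is the scale of the tube $Q$.
\end{lemma}

\begin{proof}
For each $u\in\cD$, choose $v_u\in\eta$ to maximize $u\cdot v$, and define the cap
\[
H_u=\{v\in\eta:u\cdot(v_u-v)\leq h\}.
\]
Let $\Pi$ be the projection onto the first two coordinates, and let
\[
P_u(a)=\Pi\{v\in H_u:|v-v_u|\leq3Ka\}.
\]
Let $a(u)$ be the least scale $a$ for which $P_u(a)$ lies within distance $a$ of some line through $\Pi v_u$. It exists, because any scale $a\geq2L$ will do. Choose $o(u)\in a(u)\Z^3$ within distance $a(u)$ of $v_u$.

We first check that $\eta$ has a ridge in a tube of scale $a=a(u)$ and centre $o=o(u)$. Lift the line to the plane $u\cdot(v-v_u)=0$, which stretches distances by a factor of at most $3$. The unit vector along the lifted line is orthogonal to $u$, so its coordinates are not all of the same strict sign, and its largest and smallest coordinates differ by at least $1/\sqrt3$. It is therefore within $1/K$ of a direction $\nu$. A site of $H_u$ within distance $3Ka$ of $v_u$ is within $3a+h\leq4a$ of the lifted line, so within $7a$ of $v_u+\R\nu$, and so within $8a$ of $o+\R\nu$. Hence $\eta\in B(Q,u,v_u)$ for the tube $Q$ given by $a$, $\nu$ and $o$.

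The sets $\cD(a,o)=\{u:a(u)=a,\ o(u)=o\}$ partition $\cD$, so the lemma will follow once we show that
\begin{equation}\label{eq:packing}
|\cD(a,o)|\leq CK^2(h/a)^2|\cD|=Ch^6a^{-2}|\cD|.
\end{equation}
This is trivial when $a=h^2$, so assume that $a>h^2$, and let $u\in\cD(a,o)$. By the minimality of $a$, the convex hull of $P_u(a/2)$ has width greater than $a/2$. A planar convex set of width $w$ contains a disc of radius $w/3$, so this hull contains a disc of radius $a/6$. Call its centre $y_u$, and note that $y_u$ is within $2Ka$ of $\Pi o$.

Let $u\neq u'$ be in $\cD(a,o)$. If $v\in H_u$ and $v'\in H_{u'}$, then $u'\cdot(v-v')\leq h$ and $u\cdot(v'-v)\leq h$, so
\[
(u'-u)\cdot(v-v')\leq2h.
\]
The third coordinate of $u'-u$ is zero, so the same inequality holds for points of the two projected convex hulls. Apply it to the points of the two discs that make the left-hand side largest. This gives
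\[
|u'-u|\,\big(a/3-|y_u-y_{u'}|\big)\leq2h.
\]
Thus $|y_u-y_{u'}|\leq a/6$ implies $|u-u'|\leq12h/a$. A disc of radius $2Ka$ is covered by $O(K^2)$ sets of diameter $a/6$, so $\cD(a,o)$ is covered by $O(K^2)$ sets of diameter $12h/a$. Since $h/a\geq L^{-2}$, each of these contains an $O(h^2/a^2)$ proportion of $\cD$. This proves \eqref{eq:packing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gap}]
Let $d=3$, let $L$ be large, and let $f(\emptyset)=0$. There are at most $L^4$ tubes, so Lemmas \ref{le:geometry} and \ref{le:local} give
\[
\|f\|^2\leq Ch^6\sum_Qa_Q^{-2}\|\one_{B_Q}f\|^2\leq Ch^{14}\sum_Q\cE_Q(f)+\tfrac12\|f\|^2.
\]
There are at most $h$ scales and $O(K^2)$ directions, and for each choice of these a given site lies in $O(K)$ tubes. Hence $\sum_Q\cE_Q(f)\leq Ch^7\cE_\Lambda(f)$, and $\lambda_3(L)\geq ch^{-21}\geq c(\log L)^{-63}$. Small values of $L$ follow by monotonicity, and larger values of $d$ by Lemma \ref{le:three}. Lemma \ref{le:weights} now gives \eqref{eq:survive}.
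\end{proof}

\section{Proofs of main theorems}\label{se:main}

We return to general $d\geq3$. To apply Theorem \ref{th:gap} on $\Z^d$, we must control the number of initial minus sites that contribute to a single droplet. We do this with a continuous-time relative of the rectangles process of Aizenman and Lebowitz \cite{AL}, in which two groups of sites are merged only when their minus sets actually meet.

Write $\eta^A_t$ for the process started from $A$. Call two sets \emph{close} if they are at $\ell_1$ distance at most $2$. For finite $A$ we define a partition of $A$ into \emph{families}, which becomes coarser with time. At time $0$ the families are the components of $A$ under closeness. While the sets $\eta_t^F$, for the different families $F$, are pairwise not close, they evolve using disjoint sets of clocks, and their union is $\eta_t^A$. When a site turns minus and makes some of these sets close, we merge the corresponding families. At most $5^d$ families merge at once.

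Let $s(A)\in[0,\infty]$ be the first time at which $A$ is a single family. The history of a family $F$ is the same in the process started from $F$ as in that started from $A$, so a family present at time $t$ has $s(F)\leq t$.

Let $|F|=k$ and $s(F)<\infty$. The set $\eta_t^F$ stays in the bounding box of $F$, and induction on the mergers shows that this box has $\ell_\infty$ diameter at most $2k-2$. Also $|\partial\eta_t^F|\leq2dk$. By \eqref{eq:survive}, from any such configuration the probability of surviving for a further time $t$ is at most $\exp(-c\sqrt t)$ once $t\geq Ck^2$. So by the strong Markov property, on the event $s(F)\leq t$,
\begin{equation}\label{eq:poly}
\P\big(\eta_t^F\neq\emptyset\,\big|\,s(F)\big)\leq Ck^8\big(1+t-s(F)\big)^{-4}.
\end{equation}

\begin{lemma}\label{le:families}
For every $k\geq1$,
\[
\sum_F\P\big(s(F)<\infty\big)\leq C^k,
\]
where the sum is over the translation classes of $k$-subsets of $\Z^d$.
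\end{lemma}

\begin{proof}
Define the weights
\[
g(s,k)=k^9(1+s)^2\exp\Big(\frac{k}{1+s}\Big),\qquad g(\infty,k)=0,
\]
and let $b_k=\sum_F\E\,g(s(F),k)$. The decreasing exponential factor will pay for the many places at which a large family can merge. It suffices to prove that $b_k\leq C^k$. The sets with $s(F)=0$ are connected under closeness, so they contribute at most $C^k$.

If $0<s(F)<\infty$, then the last merger unites families $F_1,\dots,F_m$, where $2\leq m\leq5^d$, of sizes $k_1\geq\dots\geq k_m$. Up to and including the first moment at which two of the processes $\eta^{F_j}$ are close, these processes have the joint law of independent copies. For independent copies, write $s_j=s(F_j)$ and $s_*=\max_js_j$.

Let $V(\eta)$ be the set of sites outside $\eta$ that are close to $\eta$, so that $|V(\eta)|\leq C|\partial\eta|$. The last merger occurs at a time $t>s_*$, when a site lying in every $V(\eta_{t-}^{F_j})$ turns minus in one of the processes. Fix the translation class of each $F_j$, and sum over the positions of $F_2,\dots,F_m$ relative to $F_1$. The total rate of such events at time $t$ is at most
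\[
m\prod_{j=1}^m\big|V(\eta_t^{F_j})\big|\leq Ck_1\cdots k_m\,\one\{\eta_t^{F_2}\neq\emptyset\}.
\]
By \eqref{eq:poly}, these classes therefore contribute to $b_k$ at most the expectation of
\begin{equation}\label{eq:integral}
Ck_1\cdots k_m\,k_2^8\int_{s_*}^\infty(1+t-s_2)^{-4}g(t,k)\,dt.
\end{equation}
Put $\sigma=2(1+s_1)^2$. For $t\geq s_*$ we have
\[
1+t\leq(1+s_2)(1+t-s_2)\qquad\text{and}\qquad\frac1{1+s_1}-\frac1{1+t}\geq\frac{\min\{t-s_1,1\}}{\sigma}.
\]
Since also $k\leq mk_1$, the quantity \eqref{eq:integral} is at most
\[
C(1+s_2)^2\prod_{j=1}^mk_j^9e^{k_j/(1+s_j)}\cdot k_1\int_{s_*}^\infty(1+t-s_2)^{-2}e^{-k_1\min\{t-s_1,1\}/\sigma}\,dt.
\]
Splitting at $t=s_1+1$, we see that $k_1$ times the integral is at most $\sigma+k_1e^{-k_1/\sigma}\leq2\sigma$. Hence \eqref{eq:integral} is at most $C\prod_jg(s_j,k_j)$, and so by independence
\[
b_k\leq C^k+C\sum_{m=2}^{5^d}\ \sum_{k_1+\dots+k_m=k}b_{k_1}\cdots b_{k_m}.
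\]
For $0<x<1/C$, the partial sums $\Phi_n=\sum_{k\leq n}b_kx^k$ thus satisfy
\[
\Phi_n\leq\frac{Cx}{1-Cx}+C\sum_{m=2}^{5^d}\Phi_{n-1}^m.
\]
If $x$ is a small enough constant, then $\Phi_n\leq3Cx\leq1$ for all $n$, by induction. Therefore $b_k\leq x^{-k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
For the lower bound, the origin may be minus initially and its clock may not ring before time $t$.

For the upper bound, note that the state of the origin at time $t$ almost surely depends on only finitely many initial states. So we may first restrict the initial minus set to a finite box. If the origin is then minus at time $t$, it belongs to $\eta_t^F$ for some family $F$, all of whose sites are initially minus. Hence
\[
\P_p(0\in\eta_t)\leq\sum_Fq^{|F|}\,\P\big(s(F)\leq t,\ 0\in\eta_t^F\big),
\]
where the sum is over all finite sets. A set of size $k$ contributes only if its bounding box contains the origin and has diameter at most $2k-2$.

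Let $k_0=\lfloor t/(\log t)^{65}\rfloor$. By Lemma \ref{le:families}, the sets of size greater than $k_0$ contribute at most
\[
\sum_{k>k_0}(2k)^d(Cq)^k\leq e^{-k_0},
\]
provided $q_0$ is small enough. The contributing sets of size at most $k_0$ lie in $[-2k_0,2k_0]^d$, so there are at most $\exp(Ck_0\log k_0)$ of them, and each has perimeter at most $2dk_0$. By \eqref{eq:survive}, together they contribute at most
\[
\exp\big(Ck_0\log k_0-ct(\log t)^{-63}\big)\leq e^{-k_0}
\]
when $t$ is large. Thus $\P_p(0\in\eta_t)\leq2e^{-k_0}$.

Finally, if the origin is minus at some time in $[t,t+1]$, then with conditional probability at least $1/e$ its clock does not ring between the first such time and $t+1$. Summing our bound over the times $t+1,t+2,\dots$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:torus}]
The number of initially minus sites whose clocks do not ring by time $\log n$ is binomial with mean $qn^{d-1}$. This gives the lower bound.

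Let $t=\log n\,(\log\log n)^{67}$ and $k=\lfloor n/3\rfloor$. Couple the processes on $\T_n^d$ and $\Z^d$ so that they have the same initial states, clocks and coins within distance $k$ of the origin. They agree at the origin at time $t$ unless there is a path of $k$ sites, ending there, whose clocks ring in order before time $t$. This has probability at most $(2dt)^k/k!=o(n^{-d})$. By Theorem \ref{th:main} and a union bound,
\[
\P_p(T>t)\leq n^d\exp\big(-t/(\log t)^{66}\big)+o(1)=o(1).\qedhere
\]
\end{proof}

\section{Cubes}\label{se:cube}

We finish with the lower bound on the lifetime of a cube. We use the weights of Lemma \ref{le:weights}, together with an exponential weight on the volume, as in Davies' method for heat kernels \cite{Davies}. The point is that the volume must change by $L^d$, while only $O(L^{d-1})$ sites are able to flip at any one time.

\begin{proof}[Proof of Theorem \ref{th:cube}]
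Restrict the chain to the subsets of $\Lambda$ with perimeter at most $2dL^{d-1}$. Each of these has at most $4dL^{d-1}$ neutral sites. Let
\[
\theta=\big(2d(d+2)+2\big)\frac{\log L}{L},
\]
and let $D$ be the diagonal matrix with entries $D(\eta)=L^{(d+2)|\partial\eta|}e^{-\theta|\eta|}$.

The symmetric part of $D^{-1}G_\Lambda D$ is obtained from $G_\Lambda$ by multiplying the off-diagonal entries by $\cosh\theta$. Since $G_\Lambda$ is negative semi-definite, the largest eigenvalue of this symmetric part is at most $C\theta^2L^{d-1}$. Also, the row and column sums of $D^{-1}JD$ are at most $e^\theta L^{-2}$. Hence
\[
\big\|D^{-1}e^{t(G_\Lambda+J)}D\big\|\leq\exp\big(CtL^{d-3}(\log L)^2\big).
\]
Since $D(\Lambda)/D(\emptyset)=\exp(-2L^{d-1}\log L)$, we obtain
\[
\P_\Lambda(\tau\leq t)=e^{t(G_\Lambda+J)}(\Lambda,\emptyset)\leq\exp\big(-2L^{d-1}\log L+CtL^{d-3}(\log L)^2\big).
\]
Taking $t=cL^2/\log L$ with $c$ small proves the theorem.
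\end{proof}

\end{document}
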